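\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\Fb}{\overline{\mathcal F(d,n)}}
\newcommand{\Fq}{\overline{\mathcal F_q(d,n)}}

\begin{document}

\title[The largest components of the space of foliations]
{The largest components of the space\\ of foliations in $\PP^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the dimension and the degree of the whole space of codimension one
foliations of degree $d$ in $\PP^n$, for all $d\ge2$ and $n\ge3$. In any
codimension $q\le n-2$, we give an explicit bound above which every
irreducible component is swept out by linear systems with a free polynomial
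as parameter. In codimension one and large degree, this leads to the complete
list of the components of dimension at least $\binom{n+d-1}{n}$. Among them are
$\lfloor d/2\rfloor$ members of a series whose first term is the exceptional
component of foliations of degree two.
\end{abstract}

\maketitle

\section{Introduction}

Let $1\le q\le n-2$. A holomorphic foliation of codimension $q$ and degree $d$
in $\PP^n$ corresponds to a $q$-form $\omega$ on $\CC^{n+1}$, unique up to a
scalar, whose coefficients are coprime homogeneous polynomials of degree $d+1$.
The form must be (i) killed by contraction with the radial field $R$ and
(ii) integrable. We write $\Fq$ for the closure of the set of these forms in
$\PP H^0(\Omega^q_{\PP^n}(d+q+1))$, and omit $q$ when it is $1$.

The irreducible components of $\Fb$ were found by Jouanolou \cite{Jou} for
$d\le1$ and by Cerveau and Lins Neto \cite{CLN} for $d=2$. For $d=3$, those
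without a rational first integral are listed in \cite{CLP}. Degree two in higher
codimension is treated in \cite{CoMu}. For arbitrary $d$ one has several
families of components, such as the rational \cite{CPV}, the logarithmic
\cite{Calvo} and the pullback ones \cite{CLE,GMQV}. Degrees have been computed
family by family \cite{CPV,FV}; that of the exceptional component of
$\overline{\mathcal F(2,3)}$ is due to Rossini and Vainsencher \cite{RV}. The work in arbitrary
degree starts from a known family, and does not tell how large an unknown
component may be. As far as we know, even the dimension of $\Fb$ has not been
determined for $d\ge3$.

We prove results that apply to all components, known or not. Put
$M_j=\binom{n+j}{n}$.
\begin{enumerate}
\item For all $d\ge2$ and $n\ge3$ we have $\dim\Fb=M_{d+1}+n-2$, and only the
rational component $\cR(1,d+1)$ has this dimension (Theorem \ref{dimension}).
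This gives the degree of the whole space, that is, the number of foliations
tangent to $M_{d+1}+n-2$ general directions (Theorem \ref{degree}).
\item In any codimension $q$, a component of dimension at least an explicit
number $B$ is \emph{linear} in the sense of Definition \ref{deflinear}
(Theorem \ref{large}). As $d\to\infty$,
\[
B/\dim\Fq\longrightarrow\kappa:=2^{-n}\sum_{i=0}^{q+1}\binom ni<1 .
\]
For $q=1$ the foliations in such a component are transversely affine. For any
$q$ and large $d$, the largest component is $\cR(1,\dots,1,d+1)$
(Corollary \ref{top}).
\item For $q=1$ and $d$ large in terms of $n$, exactly $7+\lfloor d/2\rfloor$
components have dimension at least $M_{d-1}$ (Theorem \ref{list} and
Table \ref{tab}). Of these, $\lfloor d/2\rfloor$ belong to a series $\cE(d,r)$ in which
$\cE(2,1)$ is the exceptional component and $\cE(3,2)$ is the component
$\mathrm{SLog}(2,5)$ of \cite{CLP}.
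\end{enumerate}
These statements are modelled on the theorems of Green, Voisin and Otwinowska
on the largest components of the Noether--Lefschetz locus \cite{Green,Voisin,Otw}.

The plan is to restrict the members of a component to a fixed $\PP^{q+1}$.
A fibre of the restriction map is a weighted cone, and the leading terms of its
points are sections of a sheaf attached to $d\omega$. This bounds the dimension
of the fibre. A large fibre must contain a point whose leading term has so
high a weight that no later term can correct its failure to be integrable.
That term is then integrable, and it determines the structure of the component.

The scaling which makes the fibres into cones is used in \cite[\S2.2]{CLP} to
prove connectedness. For $q=1$ our sheaf is an extension of Suwa's ideal of
unfoldings \cite{Suwa,MMQ}; compare the bundle of a Kupka component in
\cite{CS}. The kernel of $d\omega$ is also the main tool in \cite{CoMu}. Muniz
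\cite{Muniz} characterizes $\cR(1,d+1)$ by a different extremal property, the
degree of the singular scheme.

\section{The factors of $d\omega$}

In this section we also allow $n=q+1$. Let $S_j$ be the space of forms of
degree $j$ in $x_0,\dots,x_n$, and put
\[
D=d+q+1 .
\]
The \emph{total degree} of a homogeneous differential form counts both $x_i$
and $dx_i$ with degree one. Let $V$ be the space of $q$-forms of total degree
$D$ killed by $i_R$. Thus $i_Rd\omega=D\omega$ for $\omega\in V$. A form is
\emph{primitive} if its coefficients are coprime.

A $p$-form $\psi$ is \emph{decomposable} if $(i_\xi\psi)\wedge\psi=0$ for all
$\xi\in\bigwedge^{p-1}\CC^{n+1}$. Where $\psi\ne0$, the $1$-forms $i_\xi\psi$
then span a $p$-dimensional space, the \emph{support} of $\psi$. The form is
\emph{integrable} if moreover $(i_\xi\psi)\wedge d\psi=0$ for all $\xi$.
Multiplication by a rational function preserves both properties.

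\subsection{\bf Lemma.}\label{basic}
(a) Let $\psi$ be closed and decomposable, and let $Z$ be a vector field with
$L_Z\psi=c\psi$, $c\in\CC^*$. Then $d(i_Z\psi)=c\psi$, and $i_Z\psi$ is
integrable. A form $\omega\in V$ is integrable if and only if $d\omega$ is
decomposable.

(b) A primitive decomposable homogeneous $q$-form $\theta$ remains primitive on a
general subspace $\Lambda\subset\CC^{n+1}$ of dimension $q+2$. If
$i_R\theta\neq0$, the same holds in dimension $q+1$.

\begin{proof}
(a) Use Cartan's formula, and note that $i_Z\psi$ is decomposable with support
inside that of $\psi$. Apply this to $\psi=d\omega$ and $Z=R$. Conversely, an
integrable form is $u\,df_1\wedge\dots\wedge df_q$ near a general point, so its
differential is decomposable.

(b) Fix $p\in\PP^n$ with $\theta(p)\ne0$. For $\Lambda\ni p$, the restriction
vanishes at $p$ when $\Lambda\to\CC^{n+1}/\ker\theta(p)\simeq\CC^q$ is not onto.
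This condition on $\Lambda$ has codimension at least two, unless
$\dim\Lambda=q+1$ and $i_R\theta(p)=0$, when it has codimension one. So the bad
pairs $(p,\Lambda)$ have codimension at least two among all pairs.
\end{proof}

\subsection{\bf Definition.}\label{deffactor}
Let $\omega\in V$ be primitive and integrable. Regard
$\cO(-1)^{n+1}$ as the sheaf of homogeneous $1$-forms, and let
$E\subset\cO(-1)^{n+1}$ be the kernel of the product with $d\omega$. It is
reflexive of rank $q+1$. Off the zeros of $d\omega$, which have codimension at
least two, $E$ is the bundle of supports of $d\omega$. Hence
$\det E=\cO(-D)$. Put $N=E^\vee$.

A \emph{factor} of $d\omega$ is a homogeneous polynomial $q$-form which lies in
$\bigwedge^qE$ at a general point. Since $\bigwedge^qE=N(-D)$ off codimension
two,
\[
H^0(N(-k))=\{\text{factors of total degree }D-k\}.
\]
On a general line, $N$ splits as $\bigoplus_i\cO(a_i)$ with
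\[
a_0\ge\dots\ge a_q\ge1,\qquad \sum a_i=D .
\]
We call $(a_0,\dots,a_q)$ the \emph{type} of $\omega$. By semicontinuity, it is
constant on a dense open subset of each component.\medskip

Factors are decomposable. Those killed by $i_R$ are rational multiples of
$\omega$, hence polynomial multiples. So $i_R\theta\ne0$ for every nonzero factor
$\theta$ of total degree less than $D$.

\subsection{\bf Lemma.}\label{GM}
If $a_0\ge D/2+1$, then $d\omega$ has a primitive factor $\theta$ of total
degree $D-a_0$. Every factor of total degree less than $D-a_1$ is a polynomial
multiple of $\theta$.

\begin{proof}
We use the Grauert--M\"ulich theorem \cite[Theorem 3.1.2]{HL}: on a general
line, consecutive degrees in the splitting of a $\mu$-semistable torsion free
sheaf differ by at most one.

We claim that a torsion free sheaf $N$ of type $a_0\ge\dots\ge a_s\ge1$, with
$a_0\ge a_1+\dots+a_s+2$, has a rank one subsheaf of degree $a_0$. We argue by
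induction on $s$, the case $s=0$ being clear. If $s>0$, then $N$ is not
semistable. Let $N'$ be its maximal destabilizing subsheaf and $\ell$ a general
line. If $\cO(a_0)\subset N'|_\ell$, the other summands of $N'|_\ell$ have
degree at most $a_0-2$. Then $N'$ has rank one, and we are done. Otherwise
$(N/N')|_\ell$ has a summand of degree at least $a_0$. All its summands are
positive and $c_1(N')>0$, so $N/N'$ satisfies the hypothesis. By induction
$\mu(N')>\mu_{\max}(N/N')\ge a_0$, whence $c_1(N)>2a_0$, a contradiction.

For our reflexive sheaf $N$ we obtain $\cO(a_0)\subset N$, that is, a factor
$\theta$. It is primitive because $H^0(N(-k))=0$ for $k>a_0$. If $k>a_1$, a
section of $N(-k)$ takes values in the summand $\cO(a_0)$ on a general line.
So it is a rational, hence polynomial, multiple of $\theta$.
\end{proof}

Now we reverse the roles and fix the factor. Let $\theta$ be a primitive
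decomposable $q$-form of total degree $e=D-k$, $k\ge1$, with $i_R\theta\ne0$. Set
\[
K(\theta)=\{\omega\in V\mid (i_\xi\theta)\wedge d\omega=0\text{ for all }\xi\}.
\]
This is a vector space. Its members satisfy $d\omega=\gamma\wedge\theta$ for some
rational $1$-form $\gamma$, so they are integrable. If $\theta$ is integrable,
there is a linear map
\[
\delta:S_k\longrightarrow K(\theta),\qquad
\delta(P)=\tfrac1D\,i_R\,d(P\theta),\qquad d\delta(P)=d(P\theta).
\]
Write $z=(x_{q+1},\dots,x_n)$ and $\Lambda=\{z=0\}$. Let $V(\Lambda)$ be the
analogue of $V$ on $\Lambda$; it has dimension $\binom{d+q}q$.

\subsection{\bf Lemma.}\label{K}
Assume that $\theta_0=\theta|_\Lambda$ is primitive, as is the case in general
coordinates. Then
\[
\dim K(\theta)\le M_k-\binom{k+q}q+\binom{d+q}q .
\]
If $\theta$ is integrable, $\delta$ maps $S_k\cap(z)$ isomorphically onto the
kernel of the restriction $K(\theta)\to V(\Lambda)$.

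\begin{proof}
Grade forms by their degree in $z,dz$, and let $Z=\sum_{i>q}x_i\partial_{x_i}$.
Let $\omega\in K(\theta)$ have lowest term $\eta$, of degree $j\ge1$. The lowest
terms of the equations give $(i_\xi\theta_0)\wedge d\eta=0$ for $\xi$ tangent to
$\Lambda$. So $d\eta=\gamma\wedge\theta_0$ with $\gamma$ rational, and
$i_Zd\eta=P\theta_0$ with $P=\gamma(Z)$. As $\theta_0$ is primitive, $P$ is a
polynomial. It lies in $S_k$ and has degree $j$ in $z$. It determines $\eta$,
because $j\,d\eta=d(P\theta_0)$. Summing over $j$, the kernel of the restriction
has dimension at most $\dim(S_k\cap(z))=M_k-\binom{k+q}q$.

If $\theta$ is integrable, $\delta$ sends $S_k\cap(z)$ into this kernel. It does so
injectively, since $i_Zd(P\theta_0)=jP\theta_0$ for $P$ of degree $j$ in $z$.
Comparing dimensions finishes the proof.
\end{proof}

\section{Bounding the fibres of the restriction}\label{fibres}

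From now on $n\ge q+2$. Let $\Sigma$ be a component of $\Fq$, of type
$(a_0,\dots,a_q)$, and let $\widehat\Sigma\subset V$ be its affine cone, which is
stable under $GL_{n+1}$. Write $y=(x_{q+2},\dots,x_n)$ and
$\Pi=\{y=0\}\simeq\PP^{q+1}$. The \emph{weight} of a form is its degree in $y,dy$.
It is the eigenvalue of $L_Y$, where $Y=\sum_{i>q+1}x_i\partial_{x_i}$.
Restriction to $\Pi$ is the projection $\rho:V\to V_0$ onto weight zero. Put
\[
b(m)=\binom{m+q+1}{q+1}\ \ (m\ge0),\qquad b(m)=0\ \ (m<0),\qquad
c_k=\binom{k+n-q-2}{k}.
\]
Thus $c_k$ counts the monomials of degree $k$ in $y$, and
$\dim V_0=(q+2)b(d)-b(d-1)$.

Take a general $\omega\in\widehat\Sigma$. By Lemma \ref{basic},
$\omega_0=\rho(\omega)$ is primitive. Let $E_0,N_0$ be its sheaves on $\Pi$.
Restriction of $1$-forms gives a map $E|_\Pi\to E_0$, which is an isomorphism
wherever $d\omega_0\ne0$. So $\omega_0$ and $\omega$ have the same type. Filtering
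sections by their order of vanishing along a general line of $\Pi$, we find
\begin{equation}\label{h0}
h^0(N_0(-k))\le\sum_i b(a_i-k).
\end{equation}
For $k\ge1$ let
\[
\Phi_k=\{\omega'\in\widehat\Sigma\mid \omega'-\omega_0
\text{ has only terms of weight}\ge k\}.
\]

\subsection{\bf Proposition.}\label{filtration}
We have
\[
\dim\Phi_1\ge\dim\widehat\Sigma-\dim\rho(\widehat\Sigma),\qquad
\dim\Phi_{k+1}\ge\dim\Phi_k-c_k\,h^0(N_0(-k)).
\]
In particular,
\begin{equation}\label{bound}
\dim\Sigma+1\le\dim\rho(\widehat\Sigma)+\sum_{k\ge1}c_k\,h^0(N_0(-k)).
\end{equation}

\begin{proof}
The first inequality holds because $\Phi_1$ is a nonempty fibre of
$\rho|_{\widehat\Sigma}$.

Let $\omega'\in\Phi_k$, and let $\eta$ be its term of weight $k$. As $d\omega'$ is
decomposable, $(i_\xi i_Yd\omega')\wedge d\omega'=0$ for every product $\xi$ of
$q-1$ coordinate vectors. Taking lowest weights,
\[
(i_\xi i_Yd\eta)\wedge d\omega_0=0 .
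\]
So each $1$-form $i_\xi i_Yd\eta$ lies in the support of $d\omega_0$, and in
particular involves no $dy$. Hence
\begin{equation}\label{lead}
i_Yd\eta=\sum_{|\nu|=k}y^\nu\theta_\nu,\qquad\theta_\nu\in H^0(N_0(-k)).
\end{equation}
The $\theta_\nu$ determine $\eta$, since $k\,d\eta=d(i_Yd\eta)$. Therefore
$\Phi_{k+1}$ is cut out in $\Phi_k$ by at most $c_kh^0(N_0(-k))$ linear equations.

The closed set $\Phi_k$ is stable under $y\mapsto ty$. Letting $t\to0$, we see that
each of its irreducible components contains $\omega_0$, and so meets $\Phi_{k+1}$.
This proves the second inequality. Finally, $\Phi_{D+1}=\{\omega_0\}$.
\end{proof}

Define
\begin{equation}\label{B}
B=\dim V_0+q(n-q-1)+\sum_{k=1}^{\lceil D/2\rceil}c_k\,b(d+1-k).
\end{equation}

\subsection{\bf Proposition.}\label{flat}
If $\dim\Sigma\ge B$, then $d\omega_0$ has a nonzero integrable factor of total
degree at most $D/2-1$.

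\begin{proof}
Since $b$ is convex, the right side of \eqref{h0} is largest for the type
$(d+1,1,\dots,1)$, where it equals $b(d+1-k)+q\,b(1-k)$. So Proposition
\ref{filtration} gives
\[
\dim\Phi_{\lceil D/2\rceil+1}\ge\dim\Sigma+1-B\ge1 .
\]
Hence there is $\omega'=\omega_0+\eta+\cdots$ in $\widehat\Sigma$ whose first term
$\eta\ne0$ of positive weight has weight $k\ge D/2+1$.

Let $\xi$ be a product of $q$ coordinate vectors, $w$ of them in the $y$
directions. Consider the part of weight $2k-w$ of the equation
$(i_\xi d\omega')\wedge d\omega'=0$. The form $\omega'$ has no term of weight
strictly between $0$ and $k$, and none of weight $2k$ because $2k>D$. So this part is
\[
(i_\xi d\eta)\wedge d\eta=0 .
\]
Thus $d\eta$ is decomposable, and $i_Yd\eta$ is integrable by Lemma \ref{basic}(a).
Setting $y$ equal to a general constant in \eqref{lead} gives a nonzero integrable
factor of $d\omega_0$, of total degree $D-k$.
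\end{proof}

\section{Calculation of dimension}

In this section $q=1$, so $D=d+2$ and $\dim V_0=D^2-1$. As usual, $\cR(d_1,d_2)$
and $\cL(d_1,\dots,d_s)$, $s\ge3$, denote the closures of the sets of forms
\[
F_1\cdots F_s\sum\mu_i\frac{dF_i}{F_i},\qquad F_i\in S_{d_i},\quad\sum\mu_id_i=0 .
\]
They are irreducible components for $n\ge3$ \cite{CPV,Calvo}. The component
$\cR(1,d+1)$ consists of the forms $l\,dP-(d+1)P\,dl$ with $l\in S_1$ and
$P\in S_{d+1}/\CC l^{d+1}$. It has dimension $M_{d+1}+n-2$.

\subsection{\bf Theorem.}\label{dimension}
Let $d\ge2$ and $n\ge3$. Every component of $\Fb$ other than $\cR(1,d+1)$ has
dimension less than $M_{d+1}+n-2$.

\begin{proof}
For $(d,n)=(2,3)$, the five other components in \cite{CLN} have dimensions
$17$, $16$, $16$, $14$ and $13$, all less than $21$. We exclude this case.

Let $\Sigma$ have type $(D-a,a)$. If $a=1$, Lemma \ref{GM} gives a factor $dl$ with
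$l\in S_1$. Being closed and divisible by $dl$, the form $d\omega$ equals
$dl\wedge dP$ for some $P\in S_{d+1}$. Contracting with $R$ shows
$\Sigma=\cR(1,d+1)$.

Suppose $a\ge2$. The function
\[
\tau(m)=\sum_{k\ge1}c_kb(m-k)=M_m-\binom{m+2}2
\]
is convex, and $\tau(m)-\tau(m-1)=\sum_{k\ge1}c_k(m-k+1)_+$. By \eqref{h0} and
\eqref{bound},
\begin{equation}\label{a2}
\dim\Sigma+1\le D^2-1+\tau(D-a)+\tau(a)\le D^2-1+\tau(D-2)+\tau(2).
\end{equation}
We want $\dim\Sigma+1$ to be less than
\[
M_{d+1}+n-1=\tau(D-1)+\tau(1)+\binom{D+1}2+1 .
\]
This number minus the last expression in \eqref{a2} is
\[
\Delta=\sum_{k\ge1}c_k\big[(D-k)_+-(3-k)_+\big]-\binom D2+2 .
\]
For $n=3$ all $c_k$ are $1$, and $\Delta=-1$. For $n\ge4$ we have $c_1\ge2$ and
$c_2\ge3$, so $\Delta\ge-1+3(D-3)>0$, as wanted.

There remains $n=3$, $D\ge5$, where we must improve \eqref{a2} by two.

\smallskip
\emph{Case $a\ge3$.} Here $D\ge6$ and $\tau(m)=\binom{m+2}3$. The two sides of the
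second inequality in \eqref{a2} differ by at least $\binom{D-1}2-6\ge4$.

\smallskip
\emph{Case $a=2$, and $d\omega_0$ has no nonzero factor of total degree $2$.} Then
$h^0(N_0(2-D))=0$, one less than \eqref{h0} allows. Restricting to a general line
shows that $h^0(N_0(3-D))$ also falls short of \eqref{h0} by at least one.

\smallskip
\emph{Case $a=2$, and $d\omega_0$ has such a factor $\beta$ for general $\omega$.}
The form $\beta$ is primitive, since $a=2$, and $[\beta]$ varies in a $\PP^8$. Lemma
\ref{K}, applied in the plane, gives $\dim K(\beta)\le\binom D2$. Hence
$\dim\rho(\widehat\Sigma)\le\binom D2+8\le D^2-3$.
\end{proof}

\section{A parameter space for the large components}

We return to an arbitrary codimension $q\le n-2$.

\subsection{\bf Definition.}\label{deflinear}
A foliation $\omega$ is \emph{linear of order $e$} if $d\omega$ has a primitive
integrable factor $\theta$ of total degree $e\le D/2-1$. By Lemma \ref{GM}, $\theta$
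is then unique up to a scalar, and $e=D-a_0$. A component is linear of order
$e$ if its general member is.

\subsection{\bf Theorem.}\label{large}
Every component $\Sigma$ of $\Fq$ with $\dim\Sigma\ge B$ is linear.

If $\Sigma$ is linear of order $e=D-k$, it contains $\PP K(\theta)$, where $\theta$ is
the factor of a general member $\omega$. In particular it contains
$\omega+\delta(P)$ for all $P\in S_k$, and
\begin{equation}\label{layer}
M_k-\binom{k+q}q-1\le\dim\Sigma\le M_k+\binom{d+q}q+\binom{n+1}qM_{e-q}.
\end{equation}

\begin{proof}
Proposition \ref{flat} gives an integrable section of $N_0(-j)$ with
$j\ge D/2+1$. So $a_0\ge j>a_1$, and Lemma \ref{GM} gives a primitive factor
$\theta$ of $d\omega$ of total degree $D-a_0$. By the same lemma on $\Pi$, the
integrable section is proportional to $\theta|_\Pi$. Hence $\theta|_\Pi$ is integrable.

As $\Sigma$ is invariant under $GL_{n+1}$, the restriction of $\theta$ to a general
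subspace of dimension $q+2$ is integrable. Let $\alpha$ be in the support of
$\theta$ at a general point. The $(q+2)$-form $\alpha\wedge d\theta$ vanishes on
every such subspace through the point, which means that
$i_R(\alpha\wedge d\theta)=0$. Contracting $\alpha\wedge(\alpha\wedge d\theta)=0$ with
$R$ gives $\alpha(R)\,\alpha\wedge d\theta=0$. Since $i_R\theta\ne0$, the $\alpha$
with $\alpha(R)\ne0$ span the support. So $\theta$ is integrable, and $\Sigma$ is
linear.

The space $\PP K(\theta)$ is irreducible and contains $\omega$, so its general member
is primitive and it lies in $\Fq$. As $\omega$ is on no other component,
$\PP K(\theta)\subset\Sigma$. Finally, $\theta$ varies in a space of dimension
$\binom{n+1}qM_{e-q}$, and \eqref{layer} follows from Lemma \ref{K}.
\end{proof}

\subsection{\bf Corollary.}\label{layers}
Fix $n$, $q$ and $e_0\ge q$. For large $d$, a component has dimension greater than
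$\frac12(M_{D-e_0}+M_{D-e_0-1})$ if and only if it is linear of order at most $e_0$.

\begin{proof}
The sum in \eqref{B} counts the monomials of degree $d+1$ with weight between $1$
and $\lceil D/2\rceil$. The other terms are $O(d^{n-1})$. Hence
\[
\lim_{d\to\infty}\frac B{M_{d+1}}
=\frac{n!}{(n-q-2)!\,(q+1)!}\int_0^{1/2}t^{n-q-2}(1-t)^{q+1}dt=\kappa<1 .
\]
So a component above the stated threshold is linear.

The right side of \eqref{layer} is convex in $e$. For $e=e_0+1$ it is
$M_{D-e_0-1}+O(d^{n-2})$. This is below the threshold, because
$M_{D-e_0}-M_{D-e_0-1}$ grows like $d^{n-1}$. For $e=\lfloor D/2\rfloor$ it is
asymptotic to $2^{-n}\big(1+\binom{n+1}q\big)M_{d+1}$, and
$1+\binom{n+1}q<2^n$. Thus all orders $e>e_0$ are excluded. The converse follows
from the left side of \eqref{layer}.
\end{proof}

\subsection{\bf Corollary.}\label{top}
For large $d$, the only component of $\Fq$ of maximal dimension is the rational
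component $\cR(1,\dots,1,d+1)$ of \cite{CPV}. Hence
\[
\dim\Fq=M_{d+1}-\binom{d+q+1}q+q(n+1-q)-1 .
\]

\begin{proof}
Take $e_0=q$. A factor of total degree $q$ is $dl_1\wedge\dots\wedge dl_q$ with
$l_i\in S_1$. A closed $(q+1)$-form divisible by it is
$dl_1\wedge\dots\wedge dl_q\wedge dP$. Here $P\in S_{d+1}$ is unique modulo
polynomials in the $l_i$. These forms fill $\cR(1,\dots,1,d+1)$ and give the stated
dimension.
\end{proof}

\subsection{\bf Remark.}
For $q=1$ we have $\kappa=(n^2+n+2)/2^{n+1}$. The general member of
$\cR(\lfloor D/2\rfloor,\lceil D/2\rceil)$ has $d\omega=dF_1\wedge dF_2$, so
$a_0=\lceil D/2\rceil$ and it is not linear. So $\kappa$ cannot be lowered below
$2^{1-n}$. We do not know the best constant.

\section{The exceptional series}

Let $q=1$ again. Let $\beta$ be a primitive integrable $1$-form of total degree
$e=D-k$, with $h=\beta(R)/D\ne0$, and put $\alpha=\beta/h$. Contracting
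$\beta\wedge d\beta=0$ and $\beta\wedge d\omega=0$ with $R$, we obtain
\[
d\alpha=0,\qquad K(\beta)=\{\omega\in V\mid d\omega=\alpha\wedge\omega\}.
\]
So linear foliations are transversely affine. Put $F=\exp\int\alpha$ and
\[
\nabla\varphi=d\varphi-\varphi\alpha=F\,d(\varphi/F).
\]
This is a flat connection on $\cO(D)$ over $U=\PP^n\setminus\{h=0\}$, and the members of
$K(\beta)$ are $\nabla$-closed. One checks that $\delta(P)=-\nabla(hP)$. We call these
forms \emph{exact}. Lemma \ref{K} reads $\dim K(\beta)\le M_k+e-2$.

The polar divisor of $\alpha$ is exactly $h=\prod u_i^{m_i}$. By the structure of
closed rational forms \cite{CM},
\begin{equation}\label{closed}
\alpha=\sum\lambda_i\frac{du_i}{u_i}+d\Big(\frac{g}{\prod u_i^{m_i-1}}\Big),
\qquad\sum\lambda_i\deg u_i=D,
\end{equation}
for a homogeneous polynomial $g$. If some $\lambda_i$ is not an integer, $F$ is not
rational, and $\delta$ is injective. If $h$ is reduced, exact forms are logarithmic:
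\begin{equation}\label{exact}
\nabla(hP)=hP\Big(\frac{dP}P+\sum(1-\lambda_i)\frac{du_i}{u_i}\Big).
\end{equation}
For general $P$ this form is primitive, provided that no $\lambda_i$ is $1$.

\subsection{\bf Definition.}\label{series}
We call $\beta$ \emph{binary} if it involves only two linear forms. Let $\cB(d)$ be the
closure of the union of the spaces $\PP K(\beta)$, for $\beta$ binary and $e=3$.

Let $1\le r\le d-1$ be such that $s=d+r$ is odd. We define $\cE(d,r)$ as the closure
of the set of forms
\begin{equation}\label{Edr}
\omega=\frac{Q\,df-\frac s2f\,dQ}{x_0^{\,r}},\qquad
\begin{cases}
Q=x_1^2+x_0x_2,\\[2pt]
f=c\sum_{j=0}^r\binom{s/2}jx_1^{s-2j}(x_0x_2)^j+x_0^{r+1}P,
\end{cases}
\end{equation}
where $x_0,x_1,x_2$ are independent linear forms, $c\in\CC$ and $P\in S_{d-1}$.\medskip

Since $f/Q^{s/2}\equiv c$ modulo $x_0^{r+1}$, the form \eqref{Edr} is polynomial. It
has the first integral $f^2/Q^s$, and it lies in $K(\beta)$ for
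\begin{equation}\label{betaE}
\beta=\big(\tfrac s2+1\big)x_0\,dQ-rQ\,dx_0,\qquad h=x_0Q .
\end{equation}
For $(d,r)=(2,1)$, replace $x_2$ by $-2x_2$ and take $c=1$, $P=3x_3$. We recover, up to
scalars, the quadric and the cubic which define the exceptional component
\cite{CLN,RV}. The case $(3,2)$ is $\mathrm{SLog}(2,5)$ of \cite[\S3]{CLP}.
The members of $\cB(d)$ and $\cE(d,r)$ are pullbacks from weighted projective spaces,
a situation studied in \cite{GMQV}; we do not use that work.

\subsection{\bf Proposition.}\label{three}
If $e\le3$, every nonzero $\omega\in K(\beta)$ lies in one of the families of
Table \ref{tab}.

\begin{proof}
\emph{Step 1: binary $\beta$.} The case $e=1$ gives $\cR(1,d+1)$, as in Corollary
\ref{top}. Let $\beta$ involve only $x_0,x_1$, and let $\Lambda$ be as in Lemma \ref{K}.
Every form of $V$ in these two variables lies in $K(\beta)$. Hence
\begin{equation}\label{binary}
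K(\beta)=\delta\big(S_k\cap(z)\big)\oplus V(\Lambda),\qquad\dim K(\beta)=M_k+e-2 .
\end{equation}
For fixed $e$ these spaces form an irreducible family. For $e=3$ it gives $\cB(d)$.
For $e=2$ and general $\beta$, the map $\delta$ is injective, so
$K(\beta)=\delta(S_k)$. The family then gives $\cL(1,1,d)$.

If $\beta$ is not binary, \eqref{closed} leaves five possibilities. Below, $l,l',l_i,g$ are linear
forms and $Q$ is a quadric.
\begin{enumerate}
\item[(i)] $h$ is irreducible, of degree $2$ or $3$.
\item[(ii)] $h=lQ$, with $Q$ irreducible.
\item[(iii)] $h=l_1l_2l_3$, with independent factors.
\item[(iv)] $h=l^2l'$ and $\alpha=d(g/l)+\lambda\,dl/l+\lambda'dl'/l'$, with $g,l,l'$
independent.
\item[(v)] $h=l^3$ and $\alpha=d(Q/l^2)+D\,dl/l$, where $Q$ is not a polynomial in $l$
and one other linear form.
\end{enumerate}

\smallskip
\emph{Step 2: exact forms.} In (i)--(iii), formula \eqref{exact} puts them in
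$\cR(2,d)$, $\cR(3,d-1)$, $\cL(1,2,d-1)$ or $\cL(1,1,1,d-1)$. In (iv) and (v), $\beta$ is a
limit of forms with reduced $h$: replace $g/l$ by
$\varepsilon^{-1}\log(1+\varepsilon g/l)$, and $Q/l^2$ by
$\varepsilon^{-1}\log(1+\varepsilon Q/l^2)$. So the exact forms lie in the same
families.

\smallskip
\emph{Step 3: poles of a primitive.} Suppose that $\omega=\nabla\varphi$ with
$\varphi\in H^0(U,\cO(D))$. Let $j$ be the order of $\varphi$ along $u_i$. If $m_i\ge2$,
then $\nabla\varphi$ has order $j-m_i$, so $j\ge m_i$. If $m_i=1$, then
$\lambda_i\ne0$, and the leading term of $\nabla\varphi$ is
$(j-\lambda_i)\varphi\,du_i/u_i$. So $j\ge1$ or $j=\lambda_i<0$.

In the latter case put $r=-\lambda_i$. Near a general point of $u_i=0$, the function
$\varphi/F$ is a unit, and its differential $\omega/F$ is divisible by $u_i^r$.
Therefore, either $\omega$ is exact or
\begin{equation}\label{res}
\begin{gathered}
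\text{for some $i$ we have $m_i=1$, $\lambda_i=-r\in\mathbb Z_{<0}$, and}\\
\text{$\varphi/F$ is congruent to a nonzero constant modulo $u_i^{r+1}$.}
\end{gathered}
\end{equation}

\smallskip
\emph{Step 4: cases {\rm(i)--(iii)} with all $\lambda_i$ integers.} Here $F$ is
rational, and $\omega/F$ is a closed rational form on $\PP^n$. So, for some
polynomial $G$,
\[
\frac\omega F=df+\sum_{\lambda_i>0}\mu_i\frac{du_i}{u_i},\qquad
f=\frac G{\prod_{\lambda_i>0}u_i^{\lambda_i-1}},\qquad\sum\mu_i\deg u_i=0 .
\]
Suppose that all $\lambda_i$ are positive, so that $h$ divides $F$. Let
$\nabla_\varepsilon$ be the connection with residues $\lambda_i-\varepsilon\mu_i$. Then
$\omega=\lim_{\varepsilon\to0}\nabla_\varepsilon(hG+F/\varepsilon)$ is a limit of exact
forms, and Step 2 applies.

Suppose that $\lambda_1<0$. Then $\omega/F$ vanishes along $u_1=0$. All $\mu_i$ are zero:
this is clear if there is only one pole, and if there are two we are in (iii) and
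take residues in the hyperplane $u_1=0$. So $f$ is constant on each $u_i=0$ with
$\lambda_i<0$. If there are two such hypersurfaces, we are again in (iii) and they meet
off the pole, so the constants agree. Subtracting the constant from $f$, we get
$\varphi=Ff$ for which \eqref{res} fails. Thus $\omega$ is exact.

\smallskip
\emph{Step 5: the remaining cases.} We first show that $H^1_{dR}(U,\nabla)=0$.

In (i)--(iii), a general plane section of $h=0$ is a smooth conic, an irreducible cubic,
a conic and a line, or a triangle. The complements of these curves have abelian
fundamental group, and so has $U$ by the Zariski--Lefschetz theorem
\cite[Ch.~4]{Dimca}. The monodromy of $\nabla$ is a nontrivial character, so the local
system has no $H^1$. Since $\nabla$ has regular singularities, its algebraic de Rham
cohomology is that of the local system \cite[II.6.2]{Deligne}.

In (iv) and (v) we work in the chart $l=1$. In suitable affine coordinates $t_i$, either
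$\alpha-dt_1$ does not involve $t_1$, or $\alpha=d(t_1^2+\dots+t_p^2)$ with $p\ge2$. The
de Rham complex is then a tensor product. In the first case one factor is
$\partial_t-1:\CC[t]\to\CC[t]$, which is bijective. In the second, two factors are
$\partial_t-2t$, which is injective. Either way $H^1=0$.

As $U$ is affine, $\omega=\nabla\varphi$, and we may assume \eqref{res}. Then $u_i^rF$
restricts to a rational function on $u_i=0$. Cases (i) and (v) have no simple pole with
negative residue. In (iv), the restriction contains the factor $\exp(g/l)$ and is not
rational. In (iii), rationality forces all residues to be integers. They are also integers in
(ii) if $u_i=Q$.

So we are in (ii) with $u_i=l=:x_0$. The residue along $Q$ is $s/2+1$, where $s=d+r$. As
it is not an integer, $s$ is odd. Rationality says that $Q$ is a square modulo $x_0$.
Thus $Q=x_1^2+x_0x_2$, with $x_0,x_1,x_2$ independent because $Q$ is irreducible. By Step 3,
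$\varphi=Qf/x_0^r$ with $f\in S_s$, and \eqref{res} becomes
\[
f\equiv c\,Q^{s/2}\pmod{x_0^{r+1}},\qquad c\ne0 .
\]
The coefficient of $x_0^r$ in $Q^{s/2}$ is $\binom{s/2}rx_1^{s-2r}x_2^r\ne0$. It must be a
polynomial, so $2r<s$, that is, $r\le d-1$. Hence $\omega=\nabla\varphi$ is the form
\eqref{Edr}.
\end{proof}

\subsection{\bf Theorem.}\label{list}
Let $n\ge3$. For all large $d$, the irreducible components of $\Fb$ of dimension at least
$M_{d-1}$ are exactly the $7+\lfloor d/2\rfloor$ varieties of Table \ref{tab}.

\begin{table}[ht]
\caption{The largest components of $\Fb$. Here $\epsilon_a$ is $1$ if $a$ divides $d+2$, and $0$
otherwise.}\label{tab}
\begin{tabular}{lcl}
\hline\noalign{\smallskip}
Component & Order & Dimension\\
\noalign{\smallskip}\hline\noalign{\smallskip}
Rational $\cR(1,d+1)$ & 1 & $M_{d+1}+n-2$\\
Rational $\cR(2,d)$ & 2 & $M_d+M_2-2-\epsilon_2$\\
Logarithmic $\cL(1,1,d)$ & 2 & $M_d+2n$\\
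Rational $\cR(3,d-1)$ & 3 & $M_{d-1}+M_3-2-\epsilon_3$\\
Logarithmic $\cL(1,2,d-1)$ & 3 & $M_{d-1}+M_2+n-1$\\
Logarithmic $\cL(1,1,1,d-1)$ & 3 & $M_{d-1}+3n+1$\\
Binary $\cB(d)$ & 3 & $M_{d-1}+2n+3$\\
Exceptional $\cE(d,r)$, \ $1\le r<d$, \ $d+r$ odd & 3 & $M_{d-1}+3n$\\
\noalign{\smallskip}\hline
\end{tabular}
\end{table}

\begin{proof}
Each family is irreducible and contains a primitive form \eqref{exact}. Its general
member is linear of the stated order, and so determines $[\beta]$. This gives the
dimensions. For $\cB(d)$, the point $[\beta]$ depends on $2(n-1)+5$ parameters and
\eqref{binary} applies. For $\cE(d,r)$, it depends on $3n$ parameters, and the forms
\eqref{Edr} with given $\beta$ span a space of dimension $M_{d-1}+1$. For the other rows,
count the forms \eqref{exact}.

By Corollary \ref{layers} with $e_0=3$ and Proposition \ref{three}, every component of
dimension at least $M_{d-1}$ is one of these families. Conversely, each family lies in
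such a component. It remains to see that no family lies in another.

The rational and logarithmic families are components. They are distinct, since their
general members have different factorizations of $h$.

Let $\omega$ be a general member of $\cB(d)$ or $\cE(d,r)$, with factor $\beta$. Some residue
is not an integer, so $\delta$ is injective. As $\dim K(\beta)=M_{d-1}+1$, the form $\omega$ is
not exact. Suppose that $\omega$ is a limit of general members $\omega_t$ of another family,
with factors $\beta_t$. After rescaling and passing to a subsequence, $\beta_t$ tends to a
nonzero factor of $d\omega$ of total degree at most $3$. By Lemma \ref{GM}, the $\beta_t$ have
total degree $3$ and we may assume $\beta_t\to\beta$.

If the other family is rational or logarithmic, then $\omega_t$ is exact. Since $\delta$ is
injective at $\beta$, the limit $\omega$ is exact as well, a contradiction. If the other family is
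$\cB(d)$, then $\beta$ is binary, which \eqref{betaE} is not. If it is $\cE(d,r')$, then
\[
\beta=\big(\tfrac{d+r'}2+1\big)l\,dQ'-r'Q'dl
\]
for some nonzero $l\in S_1$, $Q'\in S_2$. The residues then lie in $\frac12\mathbb Z$, which
fails for a general binary $\beta$. For \eqref{betaE}, the residue along the hyperplane gives
$r'=r$.
\end{proof}

\section{A geometric interpretation}

A point $p\in\PP^n$ and a direction $v$ at $p$ impose the linear condition
$\omega_p(v)=0$. Rossini and Vainsencher \cite{RV} use these conditions to interpret the
degree of a single component. With Theorem \ref{dimension} we can count all
foliations of a given degree at once. The degree of $\cR(1,d+1)$ is due to \cite{CPV}; we
recall the short computation.

\subsection{\bf Theorem.}\label{degree}
Let $d\ge2$, $n\ge3$ and $M=\binom{n+d+1}n$. The number of codimension one foliations of degree
$d$ in $\PP^n$ which are tangent to $M+n-2$ general directions is
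\[
\deg\Fb=\binom{M+n-1}{n}-(d+2)\binom{M+n-2}{n-1}.
\]
All of them have a first integral $P/l^{d+1}$ with $l$ linear. No foliation of degree $d$
is tangent to $M+n-1$ general directions.

\begin{proof}
The hyperplanes $\omega_p(v)=0$ have no common point in $\PP V$. So $t$ general ones miss any
given subvariety of dimension less than $t$. By Theorem \ref{dimension}, $M+n-2$ of them
meet $\Fb$ only at finitely many general points of $\cR(1,d+1)$, and one more leaves nothing. For a
primitive $\omega$, the condition defines an integral hypersurface in the variety of pairs
$(p,v)$. So the incidence variety is generically reduced, and by generic smoothness the
points count with multiplicity one.

As $[l]$ varies in $\check\PP^n$, the forms $l\,dP-(d+1)P\,dl$ make up a subbundle
\[
\mathcal W\simeq\big(S_{d+1}/\cO(-d-1)\big)\otimes\cO(-1)
\]
of the trivial bundle with fibre $V$. The morphism $\PP(\mathcal W)\to\cR(1,d+1)$ is
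birational, since $dl$ is the only factor of total degree one up to scalars. With $H$ the
hyperplane class, the degree is
\[
\int_{\check\PP^n}c(\mathcal W)^{-1}=\int_{\check\PP^n}\frac{1-(d+2)H}{(1-H)^M},
\]
which is the stated number.
\end{proof}

In $\PP^3$, for example, there are $700$ foliations of degree two tangent to $21$ general
directions, $4620$ of degree three tangent to $36$, and $21280$ of degree four tangent to $57$.

\begin{thebibliography}{99}

\bibitem{Calvo} O. Calvo-Andrade, Irreducible components of the space of holomorphic
foliations, Math. Ann. 299 (1994), 751--767.

\bibitem{CS} O. Calvo-Andrade and M. Soares, Chern numbers of a Kupka component,
Ann. Inst. Fourier 44 (1994).

\bibitem{CLN} D. Cerveau and A. Lins Neto, Irreducible components of the space of
holomorphic foliations of degree two in $\mathbb{CP}(n)$, $n\ge3$, Ann. of Math. 143
(1996), 577--612.

\bibitem{CLE} D. Cerveau, A. Lins Neto and S. J. Edixhoven, Pull-back components of the space
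of holomorphic foliations on $\mathbb{CP}(n)$, $n\ge3$, J. Algebraic Geom. 10 (2001).

\bibitem{CM} D. Cerveau and J.-F. Mattei, Formes int\'egrables holomorphes singuli\`eres,
Ast\'erisque 97 (1982).

\bibitem{CoMu} M. Corr\^ea and A. Muniz, Holomorphic foliations of degree two and arbitrary
dimension, arXiv:2207.12880.

\bibitem{CLP} R. C. da Costa, R. Lizarbe and J. V. Pereira, Codimension one foliations of degree
three on projective spaces, arXiv:2102.10608.

\bibitem{CPV} F. Cukierman, J. V. Pereira and I. Vainsencher, Stability of foliations induced by
rational maps, Ann. Fac. Sci. Toulouse Math. 18 (2009); arXiv:0709.4072.

\bibitem{Deligne} P. Deligne, \'Equations diff\'erentielles \`a points singuliers r\'eguliers,
Lecture Notes in Math. 163, Springer, 1970.

\bibitem{Dimca} A. Dimca, Singularities and topology of hypersurfaces, Springer, 1992.

\bibitem{FV} V. Ferrer and I. Vainsencher, Linear pullback components of the space of codimension
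one foliations, arXiv:2003.12019.

\bibitem{GMQV} J. Gargiulo Acea, A. Molinuevo, F. Quallbrunn and S. Velazquez, Stability of pullbacks
of foliations on weighted projective spaces, arXiv:2212.12974.

\bibitem{Green} M. Green, Components of maximal dimension in the Noether--Lefschetz locus,
J. Differential Geom. 29 (1989).

\bibitem{HL} D. Huybrechts and M. Lehn, The geometry of moduli spaces of sheaves, 2nd ed., Cambridge
University Press, 2010.

\bibitem{Jou} J.-P. Jouanolou, \'Equations de Pfaff alg\'ebriques, Lecture Notes in Math. 708,
Springer, 1979.

\bibitem{MMQ} C. Massri, A. Molinuevo and F. Quallbrunn, The Kupka scheme and unfoldings,
arXiv:1509.07231.

\bibitem{Muniz} A. Muniz, Remarks on the second Chern class of a foliation, arXiv:2601.12558.

\bibitem{Otw} A. Otwinowska, Composantes de petite codimension du lieu de Noether--Lefschetz: un
argument asymptotique en faveur de la conjecture de Hodge pour les hypersurfaces, J. Algebraic Geom.
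12 (2003).

\bibitem{RV} A. Rossini and I. Vainsencher, Degree of the exceptional component of foliations of
degree two and codimension one in $\PP^3$, arXiv:1806.04814.

\bibitem{Suwa} T. Suwa, Unfoldings of complex analytic foliations with singularities, Japan. J. Math. 9
(1983), 181--206.

\bibitem{Voisin} C. Voisin, Composantes de petite codimension du lieu de Noether--Lefschetz, Comment.
Math. Helv. 64 (1989).

\end{thebibliography}
\end{document}
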